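\documentclass{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amssymb,esint,hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\grad}{\nabla}
\newcommand{\bd}{\partial}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Cl}{\mathrm{Cl}}
\newcommand{\D}{\mathcal D}
\newcommand{\Err}{\mathcal E}
\newcommand{\Sm}{\mathcal O}
\newcommand{\wt}{\widetilde}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}

\title{A Positive Mass Theorem for Continuous Spacetimes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $g$ be a continuous Lorentzian metric in dimension $n+1\ge 4$ which satisfies the dominant energy condition in the sense of approximations. Suppose that $|g-\eta|=O(|x|^{-\tau})$ near the spatial infinity of a spin hypersurface, for some $\tau>\frac{n-2}{2}$. We define an energy-momentum vector from the coefficients of $g$ alone, and prove that $E\ge|P|$ and that $E=0$ forces $g$ to be flat near the hypersurface. No second fundamental form is assumed to exist, and the range of $\tau$ is optimal.
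\end{abstract}

\maketitle

\section{Introduction}

Gromov \cite{Gr14} discovered that lower bounds on scalar curvature survive $C^0$ convergence; see also \cite{Bam}. He conjectured \cite[Section 3.11]{Gr19} that a metric on $\R^3$ with non-negative scalar curvature and $|g-g_{\rm euc}|=o(|x|^{-1})$ is flat. Mazurowski and Yao \cite{MY1} proved this for decay of order $|x|^{-1-\tau}$ and asked about the positive mass theorem that should lie behind it. They then established such a theorem for continuous metrics on $\R^3$ \cite{MY2}.

These results concern the time-symmetric case. The full positive mass theorem \cite{SY,Wi} says that the total energy-momentum of an isolated system obeying the dominant energy condition is causal. Its statement involves the second fundamental form of a slice, which is a first derivative of the spacetime metric. In this paper we show that the theorem needs no derivatives at all.

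Let $M$ be a smooth manifold of dimension $n+1\ge4$ with a continuous, time-oriented Lorentzian metric $g$. Write $\eta$ for the Minkowski metric and $G$ for the Einstein tensor.

\begin{defn}
The metric $g$ satisfies the \emph{dominant energy condition in the sense of approximations} if on each relatively compact open set there are smooth metrics $g_k\to g$ uniformly, and numbers $\nu_k\to0$, such that $G_{g_k}(u,v)\ge-\nu_k|u||v|$ for all future causal vectors $u,v$ of $g_k$. Lengths are measured in a fixed Riemannian metric.
\end{defn}

\begin{defn}
A smooth, connected, spacelike hypersurface $\Sigma$ without boundary is \emph{asymptotically flat of order $\tau$} if an open subset of $M$ is identified with a cone $\mathcal C=\{|x|>R_0,\ |t|<\kappa|x|\}$, $0<\kappa<1$, so that $\Sigma\cap\mathcal C=\{t=0\}$, the set $\Sigma-\{|x|>R\}$ is compact for each $R\ge R_0$, and $|g-\eta|=O(|x|^{-\tau})$ on $\mathcal C$.
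\end{defn}

Put $h=g-\eta$, $r=|x|$ and $\kappa_0=\kappa/(100n)$. Let $\rho(t)$ and $\psi(r)$ be the multiples of $(\kappa_0^2-t^2)_+^4$ and $((r-1)(2-r))_+^4$ with integral one. With $K_{jl}=\frac12(\bd_th_{jl}-\bd_jh_{0l}-\bd_lh_{0j})$ and $c_n^{-1}=2(n-1)|S^{n-1}|$, define
\begin{align*}
E_R&=\frac{c_n}{R^2}\int\rho(t/R)\,\psi(r/R)\,(\bd_kh_{jk}-\bd_jh_{kk})\frac{x^j}{r}\,dx\,dt,\\
(P_R)_l&=\frac{2c_n}{R^2}\int\rho(t/R)\,\psi(r/R)\,(K_{jl}-\delta_{jl}K_{kk})\frac{x^j}{r}\,dx\,dt.
\end{align*}
The derivatives are moved onto the weights, so these expressions make sense for continuous $h$. They are averages of the ADM integrals, and they tend to the ADM energy and momentum under the classical decay assumptions in $\mathcal C$.

\begin{theorem}\label{main}
Assume that $g$ is continuous and satisfies the dominant energy condition in the sense of approximations. Let $\Sigma$ be spin and asymptotically flat of order $\tau>\frac{n-2}2$. Then $E=\lim_{R\to\infty}E_R$ exists in $[0,\infty]$. If $E<\infty$, then $P=\lim_{R\to\infty}P_R$ exists and
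\[
E\ge|P|.
\]
If $E=0$, then $g$ is flat in a neighborhood of $\Sigma$.
\end{theorem}

Here \emph{flat} means that near each point there is a homeomorphism $F$ onto an open subset of Minkowski space, of class $W^{1,s}$ for some $s>n+1$, with $F^*\eta=g$ almost everywhere. When $g$ is smooth we show that the curvature tensor vanishes. For $n=3$ the spin condition is just orientability. As a consequence we obtain the Lorentzian form of Gromov's conjecture.

\begin{corollary}\label{cor-rigid}
In the setting of Theorem \ref{main}, suppose that $|g-\eta|=o(|x|^{2-n})$ on $\mathcal C$. Then $g$ is flat near $\Sigma$. If $g$ is smooth and $\Sigma$ is a Cauchy hypersurface, then $g$ is flat on all of $M$.
\end{corollary}

\begin{rem}
The hypotheses at infinity are sharp. As observed in \cite{Ch}, the flat metric $-(dt+r^{1-n/2}dr)^2+dx^2$ has order $\frac{n-2}2$ and negative energy. A static star has $|g-\eta|=O(r^{2-n})$ and is not flat. Finally, decay along $\Sigma$ alone is not enough: in Gaussian coordinates based on a Painlev\'e--Gullstrand slice, the Schwarzschild metric equals $\eta$ along that slice.
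\end{rem}

\subsection{Discussion}
In the Riemannian setting, Gromov's conjecture follows from \cite{BFM}; see \cite{YZ} for another proof and \cite{CLW} for higher dimensions. Positive mass theorems for continuous Riemannian metrics are proved in \cite{MY2} on $\R^3$ and in \cite{BG2} for small perturbations of $\R^n$. Distributional scalar curvature is treated in \cite{LL,GH}. The idea of averaging the ADM integral until no derivative remains is due to Burkhardt-Guim \cite{BG1}, and our notion of approximation is modeled on \cite{MY2}.

The low regularity spacetime theorem of \cite{BC} works with initial data in Sobolev spaces. The study of high frequency limits \cite{Bu,GW,HL} likewise assumes bounds on first derivatives. Optimal transport shows that timelike Ricci bounds are stable under uniform convergence \cite{MRS}, but it does not address the mass. To our knowledge, Theorem \ref{main} and Corollary \ref{cor-rigid} are new even for smooth vacuum spacetimes, since nothing is assumed about the decay of derivatives. We work in a fixed chart at infinity and do not study changes of chart, nor the case $E=|P|>0$.

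\subsection{Sketch of Proof}
We use Witten's spinor identity \cite{Wi,Ne,PT}. The difficulty is that the Lorentz group is not compact. A parallel spinor may be boosted by an enormous and rapidly varying amount, and the metric on a single slice does not detect this.

The first step is an a priori estimate. If a smooth metric with the dominant energy condition is $\eps$-close to $\eta$ in $C^0$, then at every scale, on each slice in a suitable family, there is a spin frame within $O(\sqrt\eps)$ of the identity whose energy is $O(\eps)$. We prove this by examining the first scale at which it fails, in the spirit of Uhlenbeck's continuity method \cite{Uh}. Comparing frames on $n+1$ transverse foliations gives an inequality of Korn type, which excludes oscillating boosts on most slices. Witten's identity with a convex weight then excludes them on the remaining slices. The mechanism is related to Gurov's stability theorem for Lorentz transformations \cite{Gu} and to geometric rigidity \cite{FJM}.

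The second step shows that the linearized Einstein tensor of $g-\eta$ controls the energy of these frames up to an error $O(\eps^2)$. At radius $R$ this error is $R^{n-2-2\tau}$, which is summable over dyadic scales precisely when $\tau>\frac{n-2}2$. Thus $E_R$ is almost monotone. If it stays bounded, the frames are good enough to serve as boundary values in Witten's argument.

\subsection{Organization}
Section \ref{s-frames} studies frames on one slice, and Section \ref{s-fol} compares different foliations. The a priori estimate is proved in Section \ref{s-apriori} and the quadratic error bound in Section \ref{s-lin}. Positivity is proved in Section \ref{s-mass} and rigidity in Section \ref{s-rigid}. Appendix \ref{app} records Witten's identity.

\section{Spin Frames}\label{s-frames}

\subsection{Definitions}
Let $\Cl$ be the real Clifford algebra of $\R^{n,1}$, with $v^2=-\eta(v,v)$ and standard generators $\gamma_0,\dots,\gamma_n$. Let $\Cl^+$ be its even part. Write $\wt u$ for the reversal of $u$, $\la u\ra$ for its scalar part, and $|u|^2=\la\wt u\gamma_0u\gamma_0\ra$. Our spinors take values in $\Cl$, with the spin group acting on the left. Right multiplication by constants is therefore parallel. The Dirac--Witten operator $\D$, the vector field $W$ and the curvature term $\mathcal R$ of a spacelike hypersurface are defined in Appendix \ref{app}.

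A smooth metric $g$ on $U\subset\R^{n,1}$ is \emph{$\eps$-flat} if $|g-\eta|\le\eps$ and $G(u,v)\ge-\eps^2|u||v|$ for future causal $u,v$. This property is preserved when a small ball is rescaled to unit size. The map $\Theta=(\eta^{-1}g)^{1/2}$ is an isometry from $g$ to $\eta$, and we use it to trivialize the spinor bundle. For commuting vector fields $\bd_j,\bd_k$ and $\Theta_k=\Theta(\bd_k)$, the spin connection satisfies
\begin{gather}
\bd_j(\wt\Phi\Psi)=\wt{\grad_j\Phi}\,\Psi+\wt\Phi\,\grad_j\Psi,\label{metric}\\
\bd_j(\wt\Psi\Theta_k\Psi)-\bd_k(\wt\Psi\Theta_j\Psi)=\wt{\grad_j\Psi}\,\Theta_k\Psi+\wt\Psi\Theta_k\grad_j\Psi-(j\leftrightarrow k).\label{torsion}
\end{gather}

Fix $2n+1$ inertial coordinate systems, called \emph{observers}, whose unit time directions $N_\alpha$ are proportional to $\bd_t$ and $\bd_t\pm\frac12\bd_j$. A \emph{slice} is a smooth graph $\{t=f(x)\}$ with $|df|<\sqrt\eps$ in the coordinates of an observer. A \emph{tile} is a slice $S$ over a closed cube $Q$. If $Q$ has side $\ell$, set
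\[
\mathfrak d(S)^2=\inf_\Psi\fint_Q|\Psi-1|^2+\ell^2|\grad\Psi|^2,
\]
where $\Psi$ is $\Cl^+$-valued and $\grad$ denotes derivatives tangent to $S$. A slice or an open set is \emph{$\delta$-regular} if $\mathfrak d\le\delta$ for all tiles in it with side less than some fixed $\ell_0$.

In this section and the next, $g$ is $\eps$-flat, $\eps\le\delta^2$, and $\delta$ is small. Constants may depend on $n$, $\ell_0$, the domains and the cut-off functions, but not on the metric. Put
\[
p=2+\frac2n,\qquad q=\frac{2n+2}{2n+1},\qquad\text{so that}\quad \frac1q=\frac12+\frac1p,\quad 2q<p,\quad 1<q<\frac{n+1}n.
\]
For a $\Cl^+$-valued $\Psi$ on a slice we always write
\[
A=\Psi-1,\qquad\omega=\grad\Psi,\qquad\Gamma=\omega-dA.
\]
We call $\Psi$ a \emph{frame} if $\|A\|_p+\|\omega\|_2\le C\delta$. It need not be invertible.

Let $T_s$ be mollification at scale $s$ along a slice. We will use two standard consequences of Calder\'on--Zygmund theory. If $\bd_ju=f_j+\bd_kF_{jk}$ and $1<m<\infty$, then
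\begin{equation}\label{necas}
\|u-T_su\|_{L^m(\R^n)}\le C(s\|f\|_m+\|F\|_m),\qquad\|u-u_Q\|_{L^m(Q)}\le C(\|f\|_m+\|F\|_m).
\end{equation}
Here $u$ is compactly supported in the first inequality, and $u_Q$ denotes the average.

\subsection{Existence of Frames}

\begin{prop}\label{poincare}
Consider a $\delta$-regular slice over a domain containing $K$, a connected finite union of open cubes. Every $\Phi\in H^1(K)$ satisfies
\[
\|\Phi-\Phi_K\|_p\le C(\delta|\Phi_K|+\|\grad\Phi\|_2).
\]
If $\|A\|_2+\|\omega\|_2\le d\le C\delta$ on $K$, then $\int_K|A|^p\le C\delta^{p-2}d^2$.
\end{prop}

\begin{proof}
On a small cube $Q'$ of side $\ell$, take a near minimizer $\Psi'$ for $\mathfrak d$. Applying the $L^1$ Poincar\'e inequality and \eqref{metric} to $\wt{\Psi'}\Phi$ gives
\[
\fint_{Q'}|\Phi-\Phi_{Q'}|\le C\delta\Big(\fint_{Q'}|\Phi|^2\Big)^{1/2}+C\Big(\ell^2\fint_{Q'}|\grad\Phi|^2\Big)^{1/2}.
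\]
Hence on a cube $Q$ of side less than $\ell_0$, the dyadic sharp function and maximal function satisfy $\Phi^\#\le C\delta(\mathsf M|\Phi|^2)^{1/2}+u$, where $u$ is the supremum of the last term over dyadic cubes. The cubes of side $\ell$ contribute at most $C\ell^{2-n(1-2/p)}\|\grad\Phi\|_2^2$ to $\|u^2\|_{p/2}$, and the exponent is positive. So $\|u\|_p\le C\|\grad\Phi\|_2$. The Fefferman--Stein inequality $\|\Phi-\Phi_Q\|_p\le C\|\Phi^\#\|_p$ of \cite{FS} now gives $\|\Phi-\Phi_Q\|_p\le C\delta\|\Phi\|_p+C\|\grad\Phi\|_2$. Chain overlapping cubes and absorb to get the first claim.

For the second, we also have $A^\#\le2\mathsf M|A|$. Therefore
\[
(A^\#)^p\le C\delta^{p-2}(\mathsf M|A|)^2+C\big(\delta(\mathsf M|A|^2)^{1/2}+u\big)^p.
\]
Integrate, apply Fefferman--Stein again, and absorb the term $\delta^p\|A\|_p^p$.
\end{proof}

\begin{prop}\label{harmonic}
On a $\delta$-regular slice over a domain $D$, and for $D'\Subset D$, there is a frame on $D'$ with $\D\Psi=0$. If some $\Psi'$ on $D$ has $\|A'\|_2+\|\omega'\|_2\le d$, then we can arrange that $\|A\|_2+\|\omega\|_2\le C\min(d,\delta)$.
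\end{prop}

\begin{proof}
Choose $D'\Subset D''\Subset D$. If $\zeta_i$ is a partition of unity, then
\begin{equation}\label{patch}
\grad\Big(\sum\zeta_i\Psi_i\Big)=\sum\zeta_i\grad\Psi_i+\sum d\zeta_i\,(\Psi_i-1).
\end{equation}
Patching near minimizers in this way, we may assume that $\Psi'$ is given on $D''$ with $d\le C\delta$. Let $Z\in H^1_0(D'')$. Proposition \ref{poincare}, for a set $K$ containing $D''$ and a cube outside it, gives $\|Z\|_2\le C\|\grad Z\|_2$. Then \eqref{witten} gives $\|\grad Z\|_2\le C\|\D Z\|_2$. So we can solve $\D^2Z=-\D\Psi'$ in $H^1_0$, with $\|\D Z\|_2\le Cd$. Put $\Psi=\Psi'+\D Z$. Applying \eqref{witten} to $\D Z$ times a cut-off bounds $\omega$ on a neighborhood of $\overline{D'}$, and Proposition \ref{poincare} bounds $\|A\|_p$.
\end{proof}

For a family of parallel hyperplanes in a $\delta$-regular open set, this construction has uniform constants on compact subsets. It is measurable in the parameter, since the correction solves a Dirichlet problem.

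\subsection{Identities on a Slice}
Let $\Err$ denote any term bounded pointwise by
\[
C(|A|+\lambda)(|A|+|\omega|+\lambda),\qquad\lambda=\eps+\sup|df|.
\]
When several fields are involved, $|A|$ and $|\omega|$ stand for the sums over all of them. Take any linear coordinates on the base of the slice, and let $v_j\in\R^{n,1}$ be the coordinate vectors. Expanding \eqref{metric} and \eqref{torsion} gives, for any $\Psi$ and $\Psi'$,
\begin{gather}
\wt\Gamma_j+\Gamma'_j=\Err+\bd_j\Err,\label{lin1}\\
[v_k,\Gamma_j]-[v_j,\Gamma_k]=\bd_j\Theta_k-\bd_k\Theta_j+\Err+\bd_j\Err+\bd_k\Err.\label{lin2}
\end{gather}
In \eqref{lin2} we used \eqref{lin1} with $\Psi'=\Psi$. Since $\Theta$ is within $O(\eps)$ of a closed form, the first two terms on its right are $\bd_jO(\eps)+\bd_kO(\eps)$.

For a function $\chi$ with $d\chi$ compactly supported, put $\mathcal N_\chi(\Phi,\Psi)=-\int W(\Phi,\Psi)\chi$, where $W$ acts on $\chi$ as a vector field, and put $\mathcal N_\chi(\Psi)=\mathcal N_\chi(\Psi,\Psi)$. If $\chi$ has compact support, \eqref{witten} says that
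\begin{equation}\label{nester}
\mathcal N_\chi(\Psi)=\int\chi\big(|\grad\Psi|^2-|\D\Psi|^2+(\mathcal R\Psi,\Psi)\big).
\end{equation}

\begin{prop}\label{slice}
Let $\Psi$ be a frame. Use the orthonormal coordinates of the observer, and take $X=\gamma_0$ in Appendix \ref{app}. Then
\begin{equation}\label{quadratic}
\mathcal N_\chi(\Psi)=\frac12\int(\bd_j\bd_k\chi-\delta_{jk}\Delta\chi)\,q_{jk}(A)+O\Big(\int_{\operatorname{supp}d\chi}|A||\omega|+\sqrt\eps\,\delta\Big),
\end{equation}
where the $q_{jk}$ are fixed quadratic forms with $q_{jk}(\gamma_0b)=2b_jb_k$ for $b\in\R^n$. Moreover,
\begin{equation}\label{constraint}
\sum_{j\ne k}\gamma_j\gamma_k\,\bd_j\omega_k=\mathcal M+\sum_j\bd_j\Err,
\end{equation}
where $\mathcal M$ has local $L^1$ norm at most $C\delta^2$.
\end{prop}

\begin{proof}
Up to $O((|A|+\sqrt\eps)|\omega|)$ we have $W^j=\sum_{k\ne j}\la\gamma_j\gamma_k\omega_k\ra$. Put $u=\la\wt\Psi\Psi\ra$ and $U_{jk}=-\la\gamma_k\wt\Psi\Theta_j\Psi\ra$. Multiply \eqref{torsion} by $\gamma_k$, take scalar parts, and sum over $k\neq j$. By \eqref{metric} the result is
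\[
2W^j=(n-1)\bd_ju-\bd_j\tr U+\bd_kU_{jk}+O((|A|+\sqrt\eps)|\omega|).
\]
The symmetric part of $U_{jk}-u\delta_{jk}$ has no term linear in $A$. Up to an error of size $\sqrt\eps\,\delta$ in $L^1$, it is the symmetric part $q_{jk}(A)$ of $-\la\gamma_k\wt A\gamma_jA\ra-\delta_{jk}\la\wt AA\ra$. For $A=\gamma_0b$ we have $\wt AA=-|b|^2$ and $\wt A\gamma_jA=2b_jb-|b|^2\gamma_j$, so $q_{jk}=2b_jb_k$. Integration by parts gives \eqref{quadratic}.

Let $\mathcal R_+=\mathcal R+C\eps^2\ge0$. By \eqref{nester} and \eqref{quadratic}, $(\mathcal R_+\Psi,\Psi)$ has local $L^1$ norm $O(\delta^2)$. Since $\mathcal R_+$ commutes with right multiplication, the same holds for $(\mathcal R_+\Psi,\Psi c)$ for each constant $c\in\Cl^+$. Now \eqref{witten} for the pair $(\Psi,\Psi c)$ gives \eqref{constraint}.
\end{proof}

\begin{lemma}\label{algebra}
Let $u\colon V\to\Cl^+$ be linear, with $\wt{u(v)}=-u(v)$ and $[v,u(v')]=[v',u(v)]$. If $V=\R^{n,1}$, then $u=0$. If $V=\R^n$, then $u(v)=\gamma_0K(v)$ with $K$ symmetric. If in addition there are $n$ hyperplanes in $\R^n$ with independent normals, each having an orthonormal basis with $\sum_ie_iu(e_i)=0$, then $u=0$.
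\end{lemma}

\begin{proof}
On $\Cl^+$, the commutator with $v$ is a multiple of the contraction $\iota_v$. The expression $\iota_v\iota_{v'}u(v'')$ is skew in $(v,v')$ and symmetric in $(v',v'')$, so it vanishes. Thus $u(v)$ is even and has degree at most one in the generators belonging to $V$. It has no scalar part, and the first two claims follow. For a hyperplane with normal $\nu$, the scalar and bivector parts of $\sum e_iK(e_i)=0$ say that $K\nu=(\tr K)\nu$. If this holds for $n$ independent normals, then $K=(\tr K)I$ and so $K=0$.
\end{proof}

\section{Comparing Foliations}\label{s-fol}

Given any observer, call its time function $y^0$, and choose $n$ others whose time functions complete it to linear coordinates $y^0,\dots,y^n$. We write $\bd_x$ for any derivative tangent to the level sets of $y^0$, and $\bd$ for any derivative. Expressions such as $\bd\Err$ denote finite sums of such terms.

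For each $\alpha$, let $\Psi^\alpha$ be a measurable field on spacetime, with $A^\alpha\in L^2$ and with $\omega^\alpha\in L^2$ along the hyperplanes $\{y^\alpha=\text{const}\}$. Thus $\Gamma^\alpha_\beta$ is defined for $\beta\ne\alpha$. Let $\Omega'$, $G'$ and $B^{\mu\nu}$ be the linearized quantities of Appendix \ref{app}.

\begin{prop}\label{koszul}
We have $\Gamma^\alpha_\beta=\Omega'_\beta+\Err+\bd\Err$. Consequently, in the coordinates $(t,x)$ of the observer $y^0$,
\begin{equation}\label{flux}
\int\mathcal N_{\phi(t,\cdot)}(\Psi^0)\,dt=-\int B^{0j}\bd_j\phi+O\big(\|\bd_x\phi\|_{C^1}\|\Err\|_1\big)
\end{equation}
whenever $\bd_x\phi$ is compactly supported.
\end{prop}

\begin{proof}
By \eqref{lin1},
\begin{equation}\label{agree}
\Gamma^\alpha_\beta-\Gamma^{\alpha'}_\beta=\Err+\bd_\beta\Err\qquad\text{for }\beta\notin\{\alpha,\alpha'\}.
\end{equation}
So the $\Gamma^\alpha$ define a single one-form modulo $\Err+\bd\Err$. Each coordinate two-plane lies in a hyperplane of one of the foliations. Hence \eqref{lin1} and \eqref{lin2} hold for all components of this form. The form $\Omega'$ satisfies the same relations, and Lemma \ref{algebra} applies to the difference. To get \eqref{flux}, write $W^j=\sum_{k\ne j}\la\gamma_0\gamma_j\gamma_k\omega_kX\ra+\Err$ and $\omega=dA+\Gamma$. The term $dA$ integrates to zero by skew symmetry in $j$ and $k$.
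\end{proof}

Now suppose that the region is $\delta$-regular, that $\Psi^\alpha$ is a frame on almost every hyperplane, and that $\|A^\alpha\|_2+\|\omega^\alpha\|_2\le\sigma\le C\delta$ in spacetime. Let $\Sm$ denote any function $F_1+F_2$ with
\[
\|F_1\|_2\le C\eps,\qquad\int|F_2|^q\le C\delta^{2q-2}\sigma^2
\]
on compact subsets. In particular $\|\Sm\|_q\le C\delta^2$. Proposition \ref{poincare} gives
\begin{equation}\label{Lp}
\int|A^\alpha|^p\le C\delta^{p-2}\sigma^2,
\end{equation}
so by H\"older's inequality every term $\Err$ is a term $\Sm$. So is $h$. The point of the next proposition is that no derivative transverse to the slices appears.

\begin{prop}\label{korn}
On compact subsets there are two representations
\[
\Gamma^0=\Sm+\bd_x\Sm+Z=\Sm+\bd_x\Sm+Z',
\]
where $\|Z\|_q+\|Z\|_{L^2_tL^1_x}\le C\delta^2$ and $\|Z'\|_2\le C\sigma$.
\end{prop}

\begin{proof}
By Proposition \ref{koszul}, every $\Gamma^\alpha_\beta$ is $\Sm+\bd\Sm$. Let $\Sm_2$ stand for $\bd\Sm+\bd_x\bd\Sm$. Then $\bd_x\Gamma^0=\Sm_2$. We compute $\bd_0\Gamma^0$ in two ways.

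First, write \eqref{constraint} on the foliation $\alpha\ne0$ in the coordinates $y$. We may replace $\omega^\alpha$ by $\Gamma^\alpha$ there. All terms on the left are $\Sm_2$ except those containing $\bd_0$. These sum to an invertible constant times $\bd_0\sum_ie_i\Gamma^\alpha(e_i)$, where $e_i$ is an orthonormal basis of $\ker dy^0\cap\ker dy^\alpha$. Using \eqref{agree}, we find
\[
\sum_ie_i\,\bd_0\Gamma^0(e_i)=\mathcal M+\Sm_2
\]
for each $\alpha=1,\dots,n$. Also, differentiating \eqref{lin1} and \eqref{lin2} shows that $\bd_0\Gamma^0$ satisfies the first two relations of Lemma \ref{algebra} modulo $\Sm_2$. The last part of that lemma gives $\bd_0\Gamma^0=\mathcal M+\Sm_2$, with $\|\mathcal M\|_1\le C\delta^2$ in spacetime.

Second, for $\beta\ne0$ choose $\alpha\notin\{0,\beta\}$. Then
\[
\bd_0\Gamma^0_\beta=\bd_0\Gamma^\alpha_\beta+\Sm_2=\bd_0\omega^\alpha_\beta-\bd_\beta\omega^\alpha_0+\bd_\beta\Gamma^\alpha_0+\Sm_2=\bd_0\omega^\alpha_\beta-\bd_\beta\omega^\alpha_0+\Sm_2.
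\]

Let $\zeta$ be a cut-off, and let $\mathsf G$ be the fundamental solution of the Euclidean Laplacian on $\R^{n+1}$. Insert either formula into $\zeta\Gamma^0=\sum_\mu\bd_\mu\mathsf G*\bd_\mu(\zeta\Gamma^0)$. Convolution with $\bd\mathsf G$ or $\bd^2\mathsf G$ locally preserves $L^2$ and $L^q$. So the terms $\Sm_2$ and those coming from $\bd\zeta$ contribute $\Sm+\bd_x\Sm$, and the terms $\bd\omega$ contribute $Z'$. Finally $Z=\bd\mathsf G*\mathcal M$ has the stated bounds, because $\bd\mathsf G$ lies locally in both $L^q$ and $L^2_tL^1_x$.
\end{proof}

\section{The A Priori Estimate}\label{s-apriori}

\begin{theorem}\label{apriori}
There are constants $M_0$ and $\eps_0$, depending only on $n$, with the following property. Let $g$ be $\eps$-flat on $U$ with $\eps\le\eps_0$. If $S$ is a tile of side $\ell\le1$ whose center is at distance more than $M_0\ell$ from $\bd U$, then $\mathfrak d(S)\le M_0\sqrt\eps$.
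\end{theorem}

\begin{proof}
Suppose not. Then there are counterexamples with $M_0\to\infty$, and with $\eps\to0$ so quickly that $\delta=M_0\sqrt\eps$ satisfies $\delta^q=o(\sqrt\eps)$. We suppress the index of the sequence and pass to subsequences freely. Write $Q_L=[-L,L]^n$.

{\bf Step 1: the first bad scale.} After shrinking $U$, we may assume that it is a ball and that $g$ is smooth on its closure. Taking $\Psi=1$ shows that very small tiles have $\mathfrak d\le\delta$. So the ratio of $\ell$ to the distance from $\bd U$ has a positive infimum among the tiles violating the theorem. Choose a violating tile $S$ whose ratio is less than twice the infimum. After translating and rescaling, $S$ is a graph $\{t=f\}$ over $Q_2$ in the coordinates of its observer, with $f(0)=0$ and $\mathfrak d(S)>\delta$. Every fixed bounded open set is eventually $\delta$-regular with $\ell_0=1$. We will show that $\mathfrak d(S)=o(\delta)$.

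{\bf Step 2: attaching a good collar.} Let $L=10n$. Use Proposition \ref{harmonic} to construct frames $\Psi^\alpha$ on a fixed large ball, and apply Proposition \ref{korn} with $\sigma=C\delta$. Since $\delta^{2q}/\sqrt\eps=o(\delta^q)$, there is a time $|t_*|<\sqrt\eps$ at which
\begin{equation}\label{good}
\Gamma^0=o(\delta)+\bd_x\,o(\delta)\quad\text{in }L^q(\{t_*\}\times Q_{L+10}).
\end{equation}
By Lipschitz extension and smoothing, we can extend $S$ to a slice $S'$ which lies in $\{t=t_*\}$ outside $Q_L$. This slice is $\delta$-regular. Let $\Psi$ be a frame on $S'$ over $Q_{L+10}$ with $\D\Psi=0$. By \eqref{lin1}, it also satisfies \eqref{good} outside $Q_L$.

In that region, \eqref{necas} and the $L^p$ bound show that $A/\delta$ converges in $L^2_{\rm loc}$ to some $a$, and that $\omega/\delta\rightharpoonup da$. We have $\sum\gamma_j\bd_ja=0$, so $a$ is smooth. Let $\xi$ be a cut-off supported in the interior of this region and equal to one on the shell $\mathcal S=Q_{L+8}-Q_{L+2}$. Replace $\Psi$ by $\Psi(1-\delta\xi a)$. The new frame has the following properties:
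\begin{itemize}
\item[(i)] $A=o(\delta)$ in $L^2(\mathcal S)$;
\item[(ii)] $\omega/\delta$ converges weakly in $L^2(Q_{L+8})$ to a form $w$ which vanishes on $\mathcal S$;
\item[(iii)] $\D\Psi/\delta$ converges \emph{strongly} in $L^2(Q_{L+8})$ to $\sum\gamma_jw_j$.
\end{itemize}

{\bf Step 3: the energy is small.} Extend $w$ by zero to $\R^n$. By \eqref{constraint}, $\sum_{j\ne k}\gamma_j\gamma_k\bd_jw_k=0$. At a frequency $\zeta$, this says that $\sum e_i\hat w(e_i)=0$ for an orthonormal basis of $\zeta^\perp$. Hence $\|\sum\gamma_jw_j\|_2=\|\Pi w\|_2$, where $\Pi$ is the orthogonal projection onto gradients.

Choose $0\le\chi\le1$ equal to one on $Q_{L+6}$ and supported in $Q_{L+7}$. By (i) and \eqref{quadratic}, $\mathcal N_\chi(\Psi)=o(\delta^2)$. Then \eqref{nester} and (iii) give
\[
\|w\|_2^2\le\limsup\int\chi\,|\omega/\delta|^2\le\|\Pi w\|_2^2\le\|w\|_2^2.
\]
So $\omega/\delta\to w$ strongly on $Q_{L+6}$, and $w=d\varphi$ for some $\varphi\in H^1$ supported in $Q_{L+2}$. Choose smooth functions $\varphi'\to\varphi$ in $H^1$, supported in $Q_{L+3}$, with $\|\varphi'\|_{C^1}\le\delta^{-1/2}$. Replace $\Psi$ by $\Psi(1-\delta\varphi')$. This is again a frame. It satisfies $\omega=o(\delta)$ in $L^2(Q_{L+6})$ and $A=o(\delta)$ in $L^2(Q_{L+6}-Q_{L+3})$.

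{\bf Step 4: the frame does not oscillate.} Write $A=\gamma_0b+A'$, where $b\in\R^n$ and $A'$ is orthogonal to $\gamma_0\R^n$. By \eqref{lin1}, \eqref{lin2} and Lemma \ref{algebra}, we have $dA'=o(\delta)+\bd_x\,o(\delta)$ in $L^q(Q_{L+6})$. By \eqref{necas}, the smallness of $A$ on the shell, and interpolation with the $L^p$ bound, $A'=o(\delta)$ in $L^2(Q_{L+6})$.

To control $b$, choose $\chi\ge0$ equal to $|x|^2$ on $Q_{L+4}$ and supported in $Q_{L+5}$. Now \eqref{nester} gives $\mathcal N_\chi(\Psi)\ge-o(\delta^2)$, while \eqref{quadratic} gives
\[
\mathcal N_\chi(\Psi)=-2(n-1)\int_{Q_{L+4}}|b|^2+o(\delta^2).
\]
Thus $b=o(\delta)$ in $L^2$ as well. Hence $\mathfrak d(S)=o(\delta)$, a contradiction.
\end{proof}

\section{The Linearized Einstein Tensor}\label{s-lin}

The frames of Theorem \ref{apriori} lead to errors of order $\eps$, which is the size of the linear term itself. We now reduce the error to $\eps^2$. Fix a future timelike vector $X$. For a spacetime ball $B$ of radius $r$, define
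\[
\mathcal A_\alpha(B)=\inf_\Psi\int_Br^{-2}|\Psi-1|^2+|\grad\Psi|^2,\qquad\mathcal A(B)=\sum_\alpha\mathcal A_\alpha(B).
\]
Here the derivatives in $\mathcal A_\alpha$ are taken along $N_\alpha^\perp$, and the sum is over all observers.

\begin{prop}\label{local}
Let $g$ be $\eps$-flat on $4B$, where $r\le1$. Let $\phi\ge0$ be supported in $B$, with $\phi\ge c_0>0$ on $\frac12B$ and $r^j|\bd^j\phi|\le1$ for $j\le2$. For each $\theta>0$ and all sufficiently small $\eps$,
\[
\int\phi\,G'(h)(N_\alpha,X)\ge c\,\mathcal A_\alpha(\tfrac12B)-\theta\mathcal A(2B)-C_\theta\,\eps^2r^{n-1},
\]
where $c>0$ does not depend on $\theta$.
\end{prop}

\begin{proof}
We may take $r=1$. By Theorem \ref{apriori}, $3B$ is $\delta$-regular with $\delta=M_0\sqrt\eps$. Proposition \ref{harmonic} gives harmonic frames on $\frac32B$ for every observer, whose spacetime size $\sigma\le C\delta$ satisfies $\sigma^2\le C(\mathcal A(2B)+\eps^2)$. Consider one of them, $\Psi$, and put
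\[
\Psi^\natural=\Psi\,(1-T_sA)
\]
for a small fixed $s$. The estimates below are spacetime estimates on a neighborhood of $\overline B$. We use the pointwise inequality
\begin{equation}\label{split}
|u|^2\le C(|u_1|^2+|u_2|^q+|u|^p)\qquad\text{when }u=u_1+u_2.
\end{equation}
If $|u|\le1$, the last term can be omitted.

Proposition \ref{korn} gives $dA=\omega-Z'+\Sm+\bd_x\Sm$. Apply \eqref{necas} after a cut-off, with $m=2$ and $m=q$. It shows that $A-T_sA$ is the sum of a term $\Sm$ and a term of $L^2$ norm $Cs\sigma$. By \eqref{split} and \eqref{Lp},
\[
\|A-T_sA\|_2\le C(s\sigma+\eps+\delta^{q-1}\sigma).
\]
Next, $|T_s\Gamma|+|T_sA|+|dT_sA|\le C_s\delta$, because $\Psi$ is a frame on each slice. The other representation in Proposition \ref{korn}, together with \eqref{split} and $\delta^2=M_0^2\eps$, gives $\|T_s\Gamma\|_2\le C_s(\eps+\delta^{q-1}\sigma)$. Now
\[
\grad\Psi^\natural=\omega-T_s\omega+T_s\Gamma-\omega\,T_sA-A\,dT_sA,
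\]
and $\sum\gamma_j\omega_j=O(\eps|\omega|)$ since $\D\Psi=0$. Therefore, once $\eps$ is small in terms of $s$,
\[
\|\Psi^\natural-1\|_2+\|\D\Psi^\natural\|_2\le Cs\sigma+C_s\eps,\qquad\|\grad\Psi^\natural\|_2\le C\sigma+C_s\eps.
\]
For the fields $\Psi^\natural$ it follows that $\|\Err\|_1\le Cs\sigma^2+C_s\eps^2$. By \eqref{nester}, \eqref{flux} and \eqref{divB},
\[
\frac12\int\phi\,G'(h)(N_\alpha,X)\ge\int\phi\,|\grad\Psi^\natural|^2-Cs\sigma^2-C_s\eps^2,
\]
where $\Psi^\natural$ belongs to the observer $\alpha$. Use $\Psi^\natural$ as a competitor for $\mathcal A_\alpha(\frac12B)$ and choose $s$ small.
\end{proof}

Let $O$ be a bounded open set. Let $\varphi$ be a smooth function on $\R^{n+1}$ which is positive in $O$ and zero on $\bd O$. Put $w=\varphi^4$ in $O$ and $w=0$ elsewhere. A vector field $V=\sum v_\alpha N_\alpha$ is \emph{admissible} if all the $v_\alpha$ are smooth and positive on $\overline O$.

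\begin{theorem}\label{weighted}
Let $V$ be admissible. There is a constant $C_0$ such that, if $g$ is $\eps$-flat on $O$ and $\eps$ is small, then
\[
J:=\int w\,G'(h)(V,X)+C_0\eps^2\ge0.
\]
For $K\Subset O$ there are fields $\Psi^\alpha$ with $\int_K|A^\alpha|^2+|\omega^\alpha|^2\le C_KJ$. For each vector field $V_1$ which is smooth on $\overline O$, we have $|\int w\,G'(h)(V_1,X)|\le C_{V_1}J$.
\end{theorem}

\begin{proof}
Choose balls $B_j$ with centers $z_j$ and radii $r_j=c\varphi(z_j)$, for a small $c$, such that the balls $\frac14B_j$ cover $O$. We can arrange that the balls $8B_j$ lie in $O$, have bounded overlap, and have comparable radii when they meet. Take a partition of unity $\zeta_j$ subordinate to the $B_j$, bounded below on $\frac12B_j$, with scale invariant derivative bounds. Apply Proposition \ref{local} to a fixed multiple of $r_j^{-4}\zeta_jwv_\alpha$, and sum over $j$ and $\alpha$:
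\[
\int w\,G'(h)(V,X)\ge\sum_jr_j^4\Big(c\,\mathcal A(\tfrac12B_j)-C\theta\mathcal A(2B_j)-C_\theta\eps^2r_j^{n-1}\Big).
\]
The series converge, since $\mathcal A(2B_j)\le Cr_j^{n-1}$ and $\sum r_j^{n+1}<\infty$. By \eqref{patch}, $\mathcal A(2B_j)$ is at most $C\sum\mathcal A(\frac12B_i)$, summed over the balls $B_i$ that meet $2B_j$. For small $\theta$ the middle term is therefore absorbed. So for large $C_0$,
\[
J\ge c\sum_jr_j^4\mathcal A(\tfrac12B_j)+\tfrac12C_0\eps^2.
\]
Patching near minimizers gives the $\Psi^\alpha$. The last claim follows by applying the first to the admissible fields $V\pm cV_1$, for small $c$.
\end{proof}

After integration by parts, the inequalities for $J$ involve no derivatives of $h$. They therefore pass to uniform limits. This gives a Lorentzian counterpart of the quantitative estimates of \cite{MY0,Le}, with the same exponent.

\begin{corollary}\label{quant}
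Let $g_0$ be smooth near a point $z$, and let $N,X$ be future timelike vectors at $z$. If $g$ satisfies the dominant energy condition in the sense of approximations and is sufficiently close to $g_0$ on a fixed neighborhood of $z$, then $G_{g_0}(N,X)\ge-C\|g-g_0\|_\infty^{1/2}$. The constant does not depend on $g$.
\end{corollary}

\begin{proof}
Use normal coordinates for $g_0$ with $N$ along $\bd_t$, and rescale by a small $r$ with $r^4\ge\|g-g_0\|_\infty$. Apply Theorem \ref{weighted} on the unit ball with an even weight, $V=\bd_t$ and $\eps=Cr^2$. The cubic Taylor term of $g_0$ integrates to zero. Hence $r^2G_{g_0}(N,X)\ge-Cr^4$.
\end{proof}

In particular, for smooth metrics our energy condition is the classical one.

\section{Positivity of the Mass}\label{s-mass}

Assume the hypotheses of Theorem \ref{main}. Put $h_R(y)=h(Ry)$, $\eps_R=CR^{-\tau}$ and $m_R=R^{2-n}$, so that $\eps_R^2=o(m_R)$. On any fixed compact subset of $\{r\ge1/100,\ |t|<\kappa r\}$, the rescaled approximating metrics are $\eps_R$-flat when $R$ is large and $k$ is large in terms of $R$.

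\subsection{Monotonicity}
Let $\chi(r)=\int_r^\infty\psi$, and let $X$ be future timelike. By \eqref{adm},
\[
\mathcal F_R(X):=\frac{E_RX^0+P_R\cdot X}{4c_n}=-\frac1{m_R}\int\rho(t)\,B^{0j}(h_R)\,\bd_j\chi.
\]

\begin{prop}\label{mono}
The limit $E$ exists in $(-\infty,\infty]$. If it is finite, then $P$ exists.
\end{prop}

\begin{proof}
Let $H'=\rho$. In the original coordinates, $\mathcal F_R=-\int B^{\mu\nu}\,\bd_\mu[H(t/R)]\,\bd_\nu[\chi(r/R)]$. Differentiate in $R$, integrate by parts, and use \eqref{divB}. This gives
\[
R\frac{d\mathcal F_R}{dR}=\frac1{2m_R}\int w\,G'(h_R)(V,X),\qquad w=\rho(t)\psi(r),\quad V=r\bd_t+t\bd_r.
\]
The weight has the form required in Theorem \ref{weighted} on $O=\{|t|<\kappa_0,\ 1<r<2\}$, and $V$ is admissible. Therefore
\[
I(R):=2R\frac{d\mathcal F_R}{dR}+C_0\frac{\eps_R^2}{m_R}\ge0.
\]
The last term is a multiple of $R^{n-2-2\tau}$, which is integrable against $dR/R$. So $\mathcal F_R(X)$ has a limit in $(-\infty,\infty]$. Take $X=\bd_t$ to get $E$. If $E$ is finite, the limits for $X=\bd_t\pm\frac12\bd_j$ have a finite sum, so both are finite.
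\end{proof}

Suppose from now on that $E<\infty$. Then $\int^\infty I(R)\,dR/R<\infty$, so we can let $R\to\infty$ along a sequence with $I(R)+I(9R/8)\to0$. We rescale by $R$ and put $L=R^n$. We replace $g$ by an approximation $g_k$ on a large compact set, with $k$ large in terms of $R$.

Let $0\le\hat\chi(r)\le1$ be equal to one for $r\le\frac32$ and to zero for $r\ge\frac74$. On $[1,2]$, the difference $\hat\chi-\chi$ is $\psi$ times a smooth function. By \eqref{divB} and the last part of Theorem \ref{weighted}, replacing $\chi$ by $\hat\chi$ changes $\mathcal F_R$ by $o(1)$. The set $\{|t|\le\kappa_0,\ \frac54\le r\le2\}$ is compact in $\frac98O$. So Theorem \ref{weighted} provides fields $\Psi^\alpha$ near it with squared size $o(m_R)$. Let $\Psi$ be the field of the observer $\bd_t$, and set
\[
d(t)^2=\int_{\{t\}\times\{5/4\le r\le2\}}|A|^2+|\omega|^2.
\]
Let $\mathcal N_t$ be $\mathcal N_{\hat\chi}$ on the slice at time $t$. By \eqref{flux},
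\begin{equation}\label{average}
\int\rho\,d(t)^2\,dt=o(m_R),\qquad\int\rho\,\mathcal N_t(\Psi)\,dt=m_R\mathcal F_R(X)+o(m_R).
\end{equation}

\subsection{Witten's Argument}
For $|t_0|\le\kappa_0$, let $\Sigma_{t_0}$ be the spacelike hypersurface which agrees with $\Sigma$ inside $r=\frac14$, lies in $\{t=t_0\}$ for $r\ge1$, and is a fixed smooth interpolation in between. It is spin, and its end is simply connected, so we may use the trivialization $\Theta$ there. For large $k$ we have $\mathcal R\ge-\nu$ on the part inside $r=L$, where $\nu=R^{-n}$.

\begin{lemma}\label{hardy}
Fix $1<a<b<c$. If $\Phi\in H^1(\Sigma_{t_0})$ vanishes for $r\ge L$, then $\|\Phi\|_{L^2(b\le r\le c)}\le C\|\grad\Phi\|_{L^2(r\ge a)}$, with $C$ independent of $R$.
\end{lemma}

\begin{proof}
Let $K\subset\{r>a\}$ be a connected finite union of cubes containing $\{b\le r\le4c\}$. Let $u_j$ be the average of $\Phi$ over $2^jK$. Theorem \ref{apriori} and Proposition \ref{poincare} give
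\begin{equation}\label{chain}
|u_j-u_{j+1}|\le C\delta_j(|u_j|+|u_{j+1}|)+C2^{-j(n-2)/2}\|\grad\Phi\|_{L^2(r\ge a)},
\end{equation}
where $\delta_j=C(2^jR)^{-\tau/2}$. Since $u_j=0$ once $2^j\ge L$, summation bounds $u_0$. Now apply Proposition \ref{poincare} on $K$.
\end{proof}

Let $\xi(r)$ be zero for $r\le\frac54$ and one for $r\ge\frac{11}8$. Let $\Xi$ equal $-\D(\xi\Psi)$ for $r\le\frac74$ and zero elsewhere. On the part of $\Sigma_t$ inside $r=L$, solve the Dirichlet problem
\[
(\D^2+2\nu)Z=\Xi,\qquad\text{and put}\qquad Y=\D Z,\quad\Psi^*=\xi\Psi+Y.
\]
By \eqref{witten}, $\|\D Z\|^2+2\nu\|Z\|^2\ge\|\grad Z\|^2$. So Lemma \ref{hardy} gives
\begin{equation}\label{Ybound}
\|Y\|_2^2+2\nu\|Z\|_2^2\le C\|\Xi\|_2^2\le C(1+d(t)^2).
\end{equation}
Note that no information about the interior of $\Sigma$ has been used beyond the energy condition.

\begin{prop}\label{quasi}
Let $\an=\{\frac32\le r\le\frac74\}$ and $\beta=d(t)^2+R^{-n}$. For almost every $t$,
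\[
c\int\hat\chi\,|\grad\Psi^*|^2+c\|Y\|^2_{L^2(\an)}\le\mathcal N_t(\Psi)+C\beta.
\]
\end{prop}

\begin{proof}
On the support of $\hat\chi$ we have $\D\Psi^*=-2\nu Z$. So \eqref{nester} and \eqref{Ybound} give
\[
\mathcal N_t(\Psi^*)\ge\int\hat\chi\,|\grad\Psi^*|^2-C\beta.
\]
Let $\zeta$ cut off between $r=L/4$ and $r=L/2$. Apply \eqref{witten} to $Y$ with the weight $(1-\hat\chi)\zeta^2$. On its support, $\|\D Y\|_2^2\le C\beta$. The term containing $d\zeta$ is at most $\frac12\int(1-\hat\chi)\zeta^2|\grad Y|^2+CL^{-2}\|Y\|_2^2$. Thus
\[
-\mathcal N_t(Y)\ge\frac12\int(1-\hat\chi)\zeta^2|\grad Y|^2-C\beta.
\]
Let $S$ be the sum of the two integrals on the right of these inequalities. For $\frac{11}8\le r\le\frac74$ we have $\grad Y=\grad\Psi^*-\grad\Psi$. Lemma \ref{hardy} applied to $\zeta Y$ therefore gives $\|Y\|^2_{L^2(\an)}\le C(S+\beta)$. The form $\mathcal N_t$ depends only on values near $\an$, and it is symmetric by \eqref{witten}. Hence
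\[
\mathcal N_t(\Psi)=\mathcal N_t(\Psi^*)-\mathcal N_t(Y)-2\mathcal N_t(\Psi,Y)\ge\tfrac12S-C\beta-Cd(t)\|Y\|_{L^2(\an)}.
\]
The result follows from Young's inequality.
\end{proof}

Multiply by $\rho(t)$, integrate, and use \eqref{average}. We find that $EX^0+P\cdot X\ge0$ for every future timelike $X$. This proves that $E\ge|P|$.

\section{Rigidity}\label{s-rigid}

Suppose that $E=0$, and take $X=\bd_t$. Let $g_m\to g$ be the approximations used along our sequence of radii. The preceding section applies equally to a compact family of smooth spacelike deformations of $\Sigma$ supported in a fixed compact set. One sequence $g_m$ serves the whole family, and $Y$ depends continuously on the deformation.

\subsection{Almost Parallel Frames}

\begin{prop}\label{parallel}
On each such deformation $\Sigma'$ there are $\Cl^+$-valued spinors $\Psi_m$ for $g_m$, precompact in $L^2_{\rm loc}$, such that $\grad\Psi_m\to0$ in $L^2_{\rm loc}$. Moreover $\wt\Psi_m\Psi_m-c_m\to0$ in $L^1_{\rm loc}$, for constants $c_m$ with $|c_m|+|c_m^{-1}|\le C$.
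\end{prop}

\begin{proof}
By \eqref{average} and Proposition \ref{quasi}, we can choose $t$, independently of the deformation, so that $d(t)^2$ and both terms on the left in that proposition are $o(m_R)$. In the original scale, this says that $\int\hat\chi|\grad\Psi^*|^2\to0$.

Work first in the rescaled picture. By \eqref{Ybound}, $\Psi^*$ is bounded in $L^2$, and $\Psi^*\to1$ in $L^2(\an)$. So \eqref{metric} shows that $\wt{\Psi^*}\Psi^*\to1$ in $L^1(\frac1{16}\le r\le\frac32)$. On $\{\frac1{16}\le r\le\frac14\}$ the hypersurface lies in $\{t=0\}$. There Proposition \ref{poincare} shows that $\Psi^*$ is $L^2$-close to a bounded constant $c$, and $\wt cc\to1$. Put $\Psi_m=\Psi^*c^{-1}$.

Return to the original scale, and apply the estimate \eqref{chain} inward along dyadic annuli. The errors $Cr^{-\tau/2}$ are summable. So on an annulus of large but fixed radius, $\Psi_m$ is as close to $1$ as we like in the averaged $L^2$ norm, for all large $m$.

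Since $g$ is continuous, near each point of $\Sigma'$ we can choose coordinates in which $g_m$ is $\eps$-flat for large $m$ and $\Sigma'$ is a slice. Here $\eps$ is arbitrarily small. By Theorem \ref{apriori}, Proposition \ref{poincare} holds on all small cubes there with arbitrarily small $\delta$. Chaining cubes shows that $\Psi_m$ is bounded in $L^p_{\rm loc}$ on $\Sigma'$. The same inequality and a Vitali covering show that $\Psi_m$ is approximated in $L^2$, uniformly for large $m$, by functions which are constant on finitely many cubes. This gives precompactness. Finally, $d(\wt\Psi_m\Psi_m)\to0$ in $L^1_{\rm loc}$ by \eqref{metric}, and $\wt\Psi_m\Psi_m$ is close to $1$ on the fixed annulus.
\end{proof}

Suppose first that $g$ is smooth. By Corollary \ref{quant} we may take $g_m=g$. A limit of the $\Psi_m$ is parallel and invertible along $\Sigma'$. Hence $\operatorname{Rm}(v,v',\cdot,\cdot)=0$ for tangent vectors $v,v'$, and so $G(N,N)=0$. The dominant energy condition forces $G=0$ along $\Sigma'$, and then the remaining components of $\operatorname{Rm}$ vanish too. The deformations $\Sigma'$ sweep out a neighborhood of $\Sigma$, on which $g$ is therefore flat.

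If $\Sigma$ is also a Cauchy hypersurface, then $G=0$ on $M$ by the conservation theorem \cite[Section 4.3]{HE}. The curvature then solves a homogeneous wave equation with zero data, so it vanishes everywhere.

\subsection{Flat Coordinates}
Now let $g$ be continuous, and fix a point of $\Sigma$. Choose coordinates in which $g=\eta$ at this point and $\Sigma=\{t=0\}$. Zoom in so that the $g_m$ are $\eps$-flat with $\eps$ small. Let $\mathbf Q=[-1,1]^{n+1}$ in the coordinates $y^\alpha$ of Section \ref{s-fol}. Each hyperplane section $\{y^\alpha=\text{const}\}$ of $\mathbf Q$ is part of a spacelike deformation of $\Sigma$. So Proposition \ref{parallel} provides measurable fields $\Psi^\alpha_m$ on $\mathbf Q$.

For points $z,z'$ which differ in a single coordinate $\beta$, let $\mathsf P_m(z',z)\in\operatorname{Spin}(n,1)$ be parallel transport along the segment. Let $\alpha\ne\beta$ and $\Psi=\Psi^\alpha_m$. On all $\beta$-lines outside a set of measure $o(1)$, the integral of $|\Psi||\grad\Psi|$ is $o(1)$ and $\wt\Psi\Psi$ is uniformly close to $c_m$. On these lines $|\Psi^{-1}|\le C|\Psi|$. Gr\"onwall's inequality then gives
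\begin{equation}\label{transport}
\Psi(z')^{-1}\,\mathsf P_m(z',z)\,\Psi(z)\to1\quad\text{in measure}.
\end{equation}
Thus the $\mathsf P_m$ are bounded in measure. Every coordinate rectangle lies in one of the hyperplanes, so its holonomy tends to $1$ in measure.

Let $\Lambda_m(z)$ be parallel transport from a base point $z_m$ to $z$, changing the coordinates one at a time in a fixed order. The order can be changed at the cost of finitely many rectangles. By Fubini's theorem we can therefore choose $z_m$ so that $\Lambda_m$ is bounded in measure and $\mathsf P_m(z',z)\Lambda_m(z)-\Lambda_m(z')\to0$ in measure. Comparing with \eqref{transport}, for each $\alpha$ we obtain
\[
\Lambda_m-\Psi^\alpha_m\,b^\alpha_m(y^\alpha)\to0\quad\text{in measure},
\]
with $b^\alpha_m$ bounded in measure. The $\Psi^\alpha_m$ are precompact on each hyperplane. Hence $\Lambda_m$ is asymptotically equicontinuous in measure under translations in every coordinate direction. A subsequence converges almost everywhere to some $\Lambda\colon\mathbf Q\to\operatorname{Spin}(n,1)$.

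On almost every hyperplane, $\Lambda$ is an $L^2$ limit point of the $\Psi^\alpha_m$ multiplied on the right by a constant. This has two consequences. By \eqref{torsion}, the $\R^{n,1}$-valued form $\wt\Lambda\Theta\Lambda$ is closed along the hyperplane. Also, Proposition \ref{poincare}, whose proof applies to boxes of any fixed shape, gives
\[
\Big(\fint|\Lambda c-(\Lambda c)_{\rm av}|^2\Big)^{1/2}\le C\sqrt\eps\,|(\Lambda c)_{\rm av}|
\]
for every constant $c$ and every coordinate cube in the hyperplane. The Gurov--Reshetnyak lemma \cite{GR} states that if a function $u\ge0$ has mean oscillation at most $\delta u_Q$ on every subcube $Q$, and $\delta$ is small in terms of $s$, then $(\fint u^s)^{1/s}\le C\fint u$. Fix $s>2n+2$. By this lemma and interpolation,
\begin{equation}\label{osc}
\|\Lambda c-(\Lambda c)_{\rm av}\|_s\le\theta\|\Lambda c\|_s
\end{equation}
on these cubes, where $\theta\to0$ as $\eps\to0$.

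Choose half of the $y^1$-sections on which $\Lambda$ has uniformly bounded $L^s$ norm. Their union meets each $y^0$-section in half its measure. So \eqref{osc} on the $y^0$-sections shows that $\Lambda\in L^s(\mathbf Q)$. It follows that $\wt\Lambda\Theta\Lambda=dF$ for some $F\in W^{1,s/2}(\mathbf Q)$. Since $\Lambda$ takes values in the spin group, $F^*\eta=g$.

It remains to show that $F$ is injective. Averaging over the $y^0$-sections and then over the $y^1$-sections shows that \eqref{osc} holds, with $2\theta$, on every cube $\mathbf Q'\subset\mathbf Q$. In particular the average of $\Lambda$ over $\mathbf Q'$ is invertible. Take $c$ to be its inverse. Then $\Lambda\Lambda(z_0)^{-1}$ is close to $1$ in the averaged $L^s$ norm, for a suitable $z_0\in\mathbf Q'$. So after a Lorentz transformation of the target, $dF$ is close to the identity in the averaged $L^{s/2}(\mathbf Q')$ norm. By Morrey's inequality, $F$ separates any two points of $\mathbf Q'$ at distance comparable to its side. Hence $F$ is injective, and it is a homeomorphism onto an open set by invariance of domain.

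This completes the proof of Theorem \ref{main}. Corollary \ref{cor-rigid} follows, because $h=o(r^{2-n})$ gives $E_R\to0$.

\appendix

\section{Witten's Identity}\label{app}

We recall the identity of \cite{Wi,Ne,PT} in our notation. Let $\Sigma$ be a spacelike hypersurface for a smooth metric, with future unit normal $N$ and orthonormal frame $e_j$. Tangent vectors act on spinors by left multiplication. Fix a future timelike $X\in\R^{n,1}$. Then $(\Phi,\Psi)=\la\wt\Psi N\Phi X\ra$ is a positive definite inner product, for which $N$ is symmetric and each $e_j$ is skew. Norms in integral identities refer to this inner product. Using the spacetime connection, define
\[
\D=\sum_je_j\grad_j,\qquad W(\Phi,\Psi)=\sum_{j\ne k}(e_je_k\grad_k\Phi,\Psi)\,e_j,\qquad\mathcal R=\frac12\Big(G(N,N)-\sum_jG(N,e_j)Ne_j\Big).
\]
The operator $\D$ is elliptic and formally self-adjoint, and
\begin{equation}\label{witten}
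\operatorname{div}_\Sigma W(\Phi,\Psi)=(\grad\Phi,\grad\Psi)-(\D\Phi,\D\Psi)+(\mathcal R\Phi,\Psi).
\end{equation}
The eigenvalues of $\mathcal R$ have the form $\frac12G(N,N\pm e)$ for a unit tangent vector $e$. So $\mathcal R\ge-C\eps^2$ on a slice in an $\eps$-flat region.

Let $G'(h)$ and $\Omega'=\Omega'(h)$ be the linearizations at $\eta$ of the Einstein tensor and of the spin connection form in the trivialization $\Theta$. Raising indices with $\eta$, put
\[
B^{\mu\nu}=-\sum_\lambda\big\la(\gamma^\mu\wedge\gamma^\nu\wedge\gamma^\lambda)\,\Omega'_\lambda X\big\ra,\qquad\text{so that}\qquad B^{0j}=\sum_{k\ne j}\la\gamma_0\gamma_j\gamma_k\Omega'_kX\ra.
\]
Linearizing \eqref{witten} with $\Phi=\Psi=1$ on all spacelike hyperplanes gives
\begin{equation}\label{divB}
\bd_\nu B^{\mu\nu}=-\tfrac12\eta^{\mu\lambda}\,G'(h)(\bd_\lambda,X).
\end{equation}
Up to a term of the form $\bd_ku$, we have $\Omega'_k=\frac18(\bd_ah_{kb}-\bd_bh_{ka})\gamma_a\gamma_b+\frac12K_{kl}\gamma_l\gamma_0$, with spatial indices $a,b,l$. Such a term contributes nothing to $\int B^{0j}\bd_j\phi$. Apart from it,
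\begin{equation}\label{adm}
B^{0j}=\tfrac14X^0(\bd_kh_{jk}-\bd_jh_{kk})+\tfrac12X^l(K_{jl}-\delta_{jl}K_{kk}).
\end{equation}

\end{document}
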